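\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\CM}{\mathcal M}
\newcommand{\BB}{M^{\mathrm{BB}}}
\newcommand{\GIT}{M^{\mathrm{GIT}}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bk}{\mathbf k}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fut}{Fut}

\title[K-moduli and the ball quotient for cubic threefolds]{The Baily--Borel compactification for cubic threefolds is a K-moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

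\begin{document}
\begin{abstract}
We determine the K-moduli compactifications of the pairs $(X,cH_X)$, where $X$ is a smooth cubic threefold, $H_X$ is its Hessian divisor and $0<c<2/5$. There is exactly one wall, at $c=2/11$. On this wall the K-moduli space is the Baily--Borel compactification of the ball quotient of Allcock--Carlson--Toledo and Looijenga--Swierstra. Below the wall it is the blow-up of the GIT quotient at the chordal cubic, and crossing the wall is a flip. This gives a modular realization of the Hassett--Keel--Looijenga program for cubic threefolds.
\end{abstract}
\maketitle

\section{Introduction}
The moduli space of smooth cubic threefolds has been compactified both by invariant theory and by Hodge theory. The GIT quotient $\GIT$ was described in \cite{All03,Yok02}, and Liu--Xu proved that it parametrizes the K-polystable limits of smooth cubics \cite{LX19}. Allcock--Carlson--Toledo \cite{ACT11} and Looijenga--Swierstra \cite{LS07} embedded the moduli space as an open subset of a ten-dimensional ball quotient. Adding two cusps gives its Baily--Borel compactification $\BB$.

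The two compactifications are related by birational morphisms
\[
 \GIT\longleftarrow\widehat M\longrightarrow\BB.
\]
The left one blows up the point of the chordal cubic, which is the secant variety of a rational normal quartic curve. The right one contracts to a cusp a rational curve $\mathcal T$, whose general point is a cubic with two $A_5$-singularities. Thus a whole divisor of $\BB$ corresponds to a single cubic, while one cusp corresponds to a one-parameter family of cubics.

In several other moduli problems, K-stability explains the relation between the GIT and Baily--Borel compactifications. For cubic surfaces, both agree with the K-moduli space \cite{ACT02,OSS16}. For quartic K3 surfaces, Laza--O'Grady proposed an interpolation, the Hassett--Keel--Looijenga program \cite{LO19}, which was realized by K-moduli of pairs in \cite{ADL23}. Kond\=o's ball quotients in genus three and four are reached at the Calabi--Yau end of a K-moduli wall crossing \cite{ADL24,ADL26}. See also \cite{HM26} for rational elliptic surfaces.

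Casalaina-Martin--Grushevsky--Hulek--Laza ask whether a picture like that of Laza--O'Grady exists for cubics \cite[Chapter 1]{CGHL23}; see also \cite[Section 7]{CL09}. To our knowledge, $\BB$ has not previously been identified with a moduli space of varieties or of pairs.

We obtain such an identification from the Hessian. For a cubic form $F$ in $x_0,\dots,x_4$, put $h(F)=\det(\partial_i\partial_jF)$. On a smooth cubic $X=(F=0)$ it cuts out a divisor $H_X\in|\OO_X(5)|$, and $-K_X-cH_X$ is ample for $c<2/5$. For rational $c\in(0,2/5)$, let $\CM_c$ be the closure of the locus of the pairs $(X,cH_X)$ in the K-moduli stack, and let $M_c$ be its good moduli space (Construction \ref{con}).

\begin{thm}[Theorem \ref{thm:BB}]\label{thm:A}
The stack $\CM_{2/11}$ is smooth, and the period map extends to an isomorphism
\[
 M_{2/11}\cong\BB.
\]
\end{thm}

The cusp $q_*$ to which $\mathcal T$ is contracted represents the pair $p_*=(X_*,D_*)$, where
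\begin{equation}\label{eq:pstar}
\begin{aligned}
 X_*&=(x_0x_3^2+x_1^2x_4-x_0x_2x_4=0),\\
 D_*&=\big(x_2(x_0x_2^2x_4-3x_1^2x_3^2)=0\big)|_{X_*}.
\end{aligned}
\end{equation}
The cubic $X_*$ is the join of two conics meeting at a point. It is GIT-unstable, but $(X_*,\frac2{11}D_*)$ is K-polystable. All of the wall crossing takes place over $q_*$.

\begin{thm}[Theorems \ref{thm:BB} and \ref{thm:flip}, Corollary \ref{cor:HKL}]\label{thm:B}
The stack $\CM_c$ is smooth for all $c\in(0,2/5)$, and $c=2/11$ is the only wall.
\begin{enumerate}
\item For $c<2/11$ we have $M_c\cong\widehat M$.
\item For $c>2/11$, the space $M_c$ is the flip of $\widehat M\to\BB$. Its points over $q_*$ are the unordered pairs of points of $\PP(2,3,4,5,6)$.
\item Let $E$ be the exceptional divisor of $\widehat M\to\GIT$, and scale the Hodge class $\lambda$ so that $\lambda+E$ is pulled back from $\GIT$. Then $M_c$ is the ample model of $\lambda+\frac{2-11c}{2+13c}E$.
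\end{enumerate}
\end{thm}

The proofs rest on two computations. The first is a formula for the limits of Hessian divisors on the chordal cubic and on $X_*$. The second is the sharp bound $\operatorname{lct}(X;H_X)\ge2/5$ for GIT-stable $X$. We pass from these to K-stability by interpolation and by a criterion for torus actions of complexity one, as is done for plane curves in \cite{ADL24}.

Section \ref{sec:pre} collects the results that we quote. In Section \ref{sec:hess} we define the moduli stack and find the limits of Hessian divisors. Section \ref{sec:lct} bounds their log canonical thresholds. In Section \ref{sec:wall} we classify the K-polystable pairs and prove the two theorems.

\section{Preliminaries}\label{sec:pre}
We work over $\mathbb C$, and the coefficient $c$ is always rational. Put $P=|\OO_{\PP^4}(3)|$, $G=\mathrm{PGL}_5$ and $c_0=2/11$.

\subsection{GIT and the ball quotient}
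Let $X_\Delta$ and $X_{A,B}$ be the cubics defined by
\[
 F_\Delta=x_0x_1x_2+x_3^3+x_4^3,\qquad
 F_{A,B}=x_0x_3^2+x_1^2x_4-x_0x_2x_4+Bx_1x_2x_3+Ax_2^3 .
\]
Then $X_*=X_{0,0}$, and $X_\ch:=X_{1,-2}$ is the chordal cubic.

\begin{thm}[\cite{All03,Yok02,LX19}]\label{thm:GIT}
A cubic threefold is GIT-stable if and only if its singularities are of types $A_1,\dots,A_4$. The other GIT-polystable cubics are $X_\Delta$ and the $X_{A,B}$ with $(A,B)\ne(0,0)$. The latter are classified by $[4A:B^2]\in\PP^1$. Every GIT-polystable cubic threefold is K-polystable.
\end{thm}

Let $\widehat P$ be the blow-up of $P^{ss}$ along the orbit of $X_\ch$. A point of $\widehat P$ over $X_\ch$ is a divisor of degree 12 on the rational normal quartic: the direction $F_{1,-2}+\varepsilon F'$ corresponds to the divisor cut out by $F'$. The normal projective variety $\widehat M$ is the quotient of the semistable locus $\widehat P^{ss}$, for a small perturbation of the linearization of $P$.

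\begin{thm}[{\cite{ACT11,LS07}; see \cite[Chapter 2]{CGHL23}}]\label{thm:ACT}
The closed orbits of $\widehat P^{ss}$ are:
\begin{enumerate}
\item[(a)] the GIT-stable cubics;
\item[(b)] the divisors of degree $12$ with all multiplicities at most $5$;
\item[(c)] the cubic $X_\Delta$;
\item[(d)] the cubics $X_{A,B}$ with $4A\ne B^2$, and the divisor $6p+6q$ with $p\ne q$.
\end{enumerate}
The orbits in \textup{(d)} form the curve $\mathcal T$. The period map extends to a morphism $\widehat M\to\BB$, which contracts $\mathcal T$ to a cusp $q_*$ and maps $\widehat M\setminus\mathcal T$ isomorphically onto $\BB\setminus\{q_*\}$.
\end{thm}

\subsection{K-moduli of pairs}
Let $\mathcal K_c$ be the stack of K-semistable $\mathbb Q$-Gorenstein smoothable log Fano pairs $(X,cD)$ such that $D\sim_{\mathbb Q}-\frac52K_X$ and $X$ has the anticanonical Hilbert polynomial of a cubic threefold.

\begin{thm}[{\cite[Theorems 1.1 and 1.2]{ADL24}, \cite{XZ20,LXZ22}}]\label{thm:K}
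For $0<c<2/5$, the stack $\mathcal K_c$ is reduced and of finite type, and its closed points are the K-polystable pairs. It has a projective good moduli space, on which the CM line bundle is ample. For $0<\varepsilon\ll1$ there are open immersions $\mathcal K_{c\pm\varepsilon}\hookrightarrow\mathcal K_c$.
\end{thm}

K-semistability is an open condition \cite{BLX22}. A K-semistable pair has a special degeneration to a unique K-polystable pair \cite[Theorem 1.3]{LWX21}. The next lemma holds because the Futaki invariant is affine in $c$.

\begin{lem}[{cf.\ \cite[Proposition 2.13]{ADL24}}]\label{lem:int}
Let $0\le c_1<c<c_2\le2/5$. Suppose that both $(X,c_iD)$ are K-semistable, where for $c_2=2/5$ this means log canonical. Then $(X,cD)$ is K-semistable. A special test configuration of $(X,cD)$ with Futaki invariant zero also has Futaki invariant zero for the coefficient $c_1$.
\end{lem}

Weights $w=(w_0,\dots,w_4)$ on the variables define a one-parameter subgroup of $G$. We call the limit of a pair obtained by keeping the terms of lowest weight its \emph{initial pair}. Suppose that the initial pair is a normal cubic with a quintic section, whose equations have weights $d$ and $d'$. Put $|w|=\sum w_i$. Up to a positive factor, the Futaki invariant of the degeneration is
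\begin{equation}\label{eq:fut}
 \Fut_c(w)=|w|-d-cd'-(2-5c)\frac{3|w|-d}{12}.
\end{equation}
Indeed, the right side is unchanged when a constant is added to all $w_i$, so we may assume $\min w_i=0$. It is then the invariant $\beta=A-S$ of the weight valuation on the initial pair. The log discrepancy is $|w|-d-cd'$ by adjunction, and the average weight of $H^0(\OO(j))$ is $j(3|w|-d)/12+O(1)$.

\begin{thm}[{\cite{IS17}, \cite[Theorem 1.31]{ACC23}; stated for pairs in \cite[Section 2.1]{ADL26}}]\label{thm:cx1}
Let $(X,\Delta)$ be a klt log Fano pair, and suppose that a maximal torus $T\subset\Aut(X,\Delta)$ has dimension $\dim X-1$. Call a $T$-invariant prime divisor on $X$ vertical if it has a dense $T$-orbit. Then $(X,\Delta)$ is K-polystable provided that the Futaki character of $T$ vanishes, $\beta>0$ for the vertical divisors, and $\beta=0$ for the other $T$-invariant prime divisors on $X$.
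\end{thm}

\subsection{Log canonical thresholds}
We use the following standard facts; see \cite{Kol13}.
\begin{enumerate}
\item[(L1)] Give nonnegative weights to coordinates centered at $p$. If the initial pair is lc at $p$, then so is the original pair. On a smooth variety, restriction to a smooth subvariety through $p$ does not increase the threshold at $p$.
\item[(L2)] A pair that is homogeneous for positive weights is lc if it is lc outside the origin and the weight valuation has nonnegative log discrepancy.
\item[(L3)] On a smooth germ of dimension at most three, the threshold is at least $1/2$ if the multiplicity is at most two, or if the leading form is a cubic that is not a cube. The curve $\xi(\xi^2+z^4)=0$ has threshold $1/2$, and $\xi^m+z^n=0$ has threshold $\min\{1,\frac1m+\frac1n\}$.
\end{enumerate}

\section{The K-moduli of Hessian pairs}\label{sec:hess}

\begin{construction}\label{con}
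Let $P^\circ\subset P$ be the locus of integral cubics, and let $W\to P^\circ$ be the projective bundle with fibers $|\OO_X(5)|$. The assignment $F\mapsto h(F)\bmod F$ is a section of a twist of the underlying vector bundle. Let $Z\subset P^\circ$ be its zero scheme. The closure $U\subset W$ of the locus of pairs $(X,H_X)$ is the blow-up of $P^\circ$ along $Z$. Denote its exceptional divisor by $E$, and let $U_c\subset U$ be the open set where $(X,cD)$ is K-semistable. It contains all smooth cubics, by Proposition \ref{prop:ps} below.

Define $\CM_c\subset\mathcal K_c$ to be the reduced closure of the image of $U_c$. Its good moduli space $M_c$ is a closed subvariety of that of $\mathcal K_c$ \cite{Alp13}.
\end{construction}

For a cubic threefold we have $H^1(\OO_X)=H^2(\OO_X)=H^1(\OO_X(1))=0$ and $\operatorname{Pic}X=\mathbb Z\cdot\OO_X(1)$. Hence a small flat deformation of a pair in $W$ is again in $W$, and isomorphisms between such pairs come from $G$. Since $\mathcal K_c$ is constructed from the Hilbert schemes of $X$ and $D$, it follows that
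\begin{equation}\label{eq:open}
 [U_c/G]\subset\CM_c\ \text{ is an open substack.}
\end{equation}

\subsection{Limits of Hessian divisors}
We write $\adj$ for the adjugate of a matrix.

\begin{lem}\label{lem:var}
Let $F$ be a cubic form, and let $\ba,\bb\in\mathbb C^5$ be independent vectors with $dF(\ba)=dF(\bb)=0$. Put $x=\ba+\bb$ and $\bk=\ba-\bb$. Suppose that $dF(x)\ne0$ and that the Hessian matrix of $F$ at $x$ has rank at least $4$. Then its adjugate is $\kappa\,\bk\bk^T$ with $\kappa\ne0$. If $F'$ is a cubic form and $x+\varepsilon y$ lies on $F+\varepsilon F'=0$, where $\varepsilon^2=0$, then
\[
 h(F+\varepsilon F')(x+\varepsilon y)=8\varepsilon\kappa\,\big(F'(\ba)+F'(\bb)\big).
\]
\end{lem}
\begin{proof}
View cubic forms as symmetric trilinear forms. Then $F(\ba,\ba,\cdot)=F(\bb,\bb,\cdot)=0$. So the Hessian matrix $6F(x,\cdot,\cdot)$ kills $\bk$, which gives the first claim. The left side of the formula is therefore
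\[
 6\varepsilon\kappa\big(F(y,\bk,\bk)+F'(x,\bk,\bk)\big).
\]
The condition on $y$ reads $3F(x,x,y)+F'(x)=0$, so
\[
 F(y,\bk,\bk)=-2F(\ba,\bb,y)=-F(x,x,y)=\tfrac13F'(x).
\]
Finally, the mixed terms cancel in $\frac13F'(x)+F'(x,\bk,\bk)=\frac43(F'(\ba)+F'(\bb))$.
\end{proof}

Let $X$ be $X_\ch$ or $X_*$, and let $R$ be its singular locus with the reduced structure. For $X_\ch$ it is the rational normal quartic. For $X_*$ it is a union of two conics, with a node at $[0:0:1:0:0]$. A general point of the cone over $X$ is $\ba+\bb$, where
\begin{equation}\label{eq:param}
\begin{array}{llll}
X_\ch:&\ba=\alpha_1(1,s,s^2,s^3,s^4),&\bb=\alpha_2(1,t,t^2,t^3,t^4),&\delta:=s-t,\\
X_*:&\ba=\alpha_1(1,s,s^2,0,0),&\bb=\alpha_2(0,0,t^2,t,1),&\delta:=1.
\end{array}
\end{equation}
In both cases
\[
 \kappa=-4\alpha_1\alpha_2\delta^4 .
\]
For $X_*$ this holds because the $(0,0)$-cofactor of the Hessian matrix is $-4x_0^3x_4$. For $X_\ch$, both sides are $\mathrm{SL}_2$-invariant and of degree two on the open $\mathrm{GL}_2$-orbit of the cone. They agree at $(1,0,0,0,1)$, where $F_{1,-2}$ and $F_{0,0}$ have the same Hessian matrix.

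A section $g\in H^0(R,\OO_R(3))$ gives polynomials $g_1,g_2$ by $g(\ba)=\alpha_1^3g_1(s)$ and $g(\bb)=\alpha_2^3g_2(t)$. For $X_\ch$ they are equal and of degree at most 12. For $X_*$ they have degree at most 6 and the same coefficient in degree 6.

\begin{prop}\label{prop:smooth}
Let $X$ be $X_\ch$ or $X_*$. Near $X$, the scheme $Z$ is smooth and equals the closure of $G\cdot X_\ch$. Hence $U$ is smooth along its fiber over $X$. This fiber consists of the pairs $(X,D_g)$ with $[g]\in\PP H^0(R,\OO_R(3))$, where the quintic equation of $D_g$ pulls back under \eqref{eq:param} to
\begin{equation}\label{eq:Dg}
 \alpha_1\alpha_2\delta^4\big(\alpha_1^3g_1(s)+\alpha_2^3g_2(t)\big).
\end{equation}
\end{prop}
\begin{proof}
By Lemma \ref{lem:var}, $X\in Z$, and the differential of the section defining $Z$ sends $F'$ to a fixed nonzero multiple of \eqref{eq:Dg}, with $g=F'|_R$. Its kernel consists of the cubics containing $R$. Cubic forms surject onto the 13-dimensional space $H^0(R,\OO_R(3))$, so $\dim T_XZ=34-13=21$.

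The orbit $G\cdot X_\ch\subset Z$ also has dimension $24-3=21$. It contains $X_{B^2/4,B}$ for $B\neq0$, so its closure contains $X_*$. This proves the claim about $Z$. The fiber of the blow-up is the projectivized normal space, embedded in $|\OO_X(5)|$ by the differential.
\end{proof}

\subsection{The pair $p_*$}
Expanding the determinant gives
\begin{equation}\label{eq:hAB}
 h(F_{A,B})\equiv-8(4A-B^2)\,h_B\pmod{F_{A,B}},
\end{equation}
where
\[
 h_B=x_2\big(x_2^2(x_0x_4-Bx_1x_3)-3x_1^2x_3^2\big).
\]
Differentiating in $A$ shows that $h_B$ defines $D_g$ with $g=x_2^3|_R$ on $X_\ch$ and on $X_*$. So the pairs $(X_{A,B},(h_B=0))$ form a family in $U$ over $\mathbb A^2$. The fiber over the origin is $p_*$, with $(g_1,g_2)=(s^6,t^6)$. The other fibers represent the orbits of type (d) in Theorem \ref{thm:ACT}.

The pair $p_*$ is fixed by the two-dimensional torus $T$ with weights
\[
 w(m,n)=(2m,m,0,n,2n).
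\]
Both equations in \eqref{eq:pstar} have weight $2(m+n)$, so \eqref{eq:fut} gives
\begin{equation}\label{eq:futT}
 \Fut_c(w(m,n))=\frac{(m+n)(11c-2)}{12}.
\end{equation}
Every pair of type (d) has initial pair $p_*$ for $w(-1,-1)$.

The group $\Aut(X_*)$ acts faithfully on $R$ and fixes the node. It contains $T$, the involution $x_i\leftrightarrow x_{4-i}$, and the translations $s\mapsto s+\mu$, given by
\[
 (x_1,x_2)\mapsto(x_1+\mu x_0,\ x_2+2\mu x_1+\mu^2x_0).
\]
Hence it is generated by the affine transformations of $s$ and of $t$ and by their exchange. In particular, the stabilizer of $p_*$ is $T\rtimes\mathbb Z/2$.

\section{Log canonical thresholds of Hessian divisors}\label{sec:lct}

\subsection{Cubics with infinite automorphism group}
\begin{lem}\label{lem:lc}
\leavevmode
\begin{enumerate}
\item Let $X$ be $X_\ch$ or $X_*$. Suppose that every zero of $g$ is a smooth point of $R$ and has multiplicity at most $5$. Then $(X,\frac25D_g)$ is lc.
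\item The pair $(X_*,cD_*)$ is klt for $c<1/3$.
\item The pair $(X_\Delta,\frac25H_{X_\Delta})$ is lc.
\end{enumerate}
\end{lem}
\begin{proof}
The boundary of a Calabi--Yau pair is the polar divisor of a rational pluricanonical form, which we write with fractional exponents. Log discrepancies depend only on this form, and their signs are preserved under finite extensions of the function field \cite[2.42]{Kol13}.

In the coordinates \eqref{eq:param}, the residue form on the cone over $X$ is $\pm\delta^2\,d\alpha_1\,d\alpha_2\,ds\,dt$. For $X_*$, divide $dx_0dx_1dx_3dx_4$ by $\partial_2F=-\alpha_1\alpha_2$. For $X_\ch$, divide $dx_0dx_1dx_2dx_3$, whose Jacobian is $\pm\alpha_1\alpha_2\delta^4$, by $\partial_4F=-\alpha_1\alpha_2\delta^2$.

For (1), take $c=2/5$ and the boundary $cD_g$. For (2), take $c=1/3$ and the boundary $cD_*+\frac16(x_0x_4=0)$. Set $\alpha_1=1$, $\alpha_2=\rho$ and $\mu=\rho^3g_2/g_1$. In both cases the form is
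\[
 \frac{\delta^2\,ds\,dt\,d\rho}{(\rho\delta^4)^{1-3c/2}(g_1+\rho^3g_2)^c}
 =\frac{\delta^{6c-2}}3\,\frac{ds}{g_1^{c/2}}\,\frac{dt}{g_2^{c/2}}\,\frac{d\mu}{\mu^{1-c/2}(1+\mu)^c}.
\]
Regard the right side as a form on $(\PP^1)^3$ with coordinates $s,t,\mu$. For $X_\ch$ we may assume $\deg g_1=12$. Since $6c-2\ge0$, the poles lie on fibers of the three projections. Their orders are at most one. Indeed, the zeros of $g_i$ have multiplicity at most $2/c$, and the order along $s=\infty$ or $t=\infty$ is $0$ for $X_\ch$ and $2-3c$ for $X_*$. So both pairs are lc. This proves (1). Since $X_*$ is smooth outside $(x_0x_4=0)$, lowering the coefficients gives (2).

On $X_\Delta$ the Hessian is a multiple of $x_3x_4(x_3^3+x_4^3)$. On the chart $x_4=1$ the form is
\[
 \frac{dx_0}{x_0}\,\frac{dx_1}{x_1}\,\frac{dx_3}{(x_3^4+x_3)^{2/5}},
\]
which gives (3).
\end{proof}

The rest of this section proves the following bound.

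\begin{thm}\label{thm:lct}
If $X$ is a GIT-stable cubic threefold, then $X\notin Z$ and $(X,\frac25H_X)$ is lc. If $X$ has an $A_4$-singularity, then this pair is not klt.
\end{thm}

Fix a GIT-stable $X=(F=0)$. Its singular points have corank at most one. Moreover, there is no nonzero weight vector of sum zero for which all monomials of $F$ have nonnegative weight.

\subsection{Smooth points}
Where $X$ is the graph of a function $\varphi$ in affine linear coordinates, $H_X$ is defined by the Hessian determinant of $\varphi$.

\begin{lem}\label{lem:reduce}
Let $p\in X$ be a smooth point. Then either $(X,\frac25H_X)$ is lc at $p$, or the tangent hyperplane section at $p$ is singular along a line through $p$.
\end{lem}
\begin{proof}
Write $F=x_0^2z+x_0q(y)+f(y)+zf'(y,z)$ with $y=(y_1,y_2,y_3)$. Then $X$ is the graph $z=-q-f+O(|y|^4)$, and the tangent section is $x_0q+f=0$. We apply (L3), according to the rank of $q$.

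If $q$ has rank three, then $p\notin H_X$. If $q=y_1y_2$, the linear term of the Hessian is a nonzero multiple of $f_{33}$. If this vanishes, then $f\in(y_1,y_2)^2$.

If $q=y_1^2$, the quadratic term is a nonzero multiple of $f_{22}f_{33}-f_{23}^2$. Suppose that this vanishes. A linear space of singular symmetric $2\times2$ matrices has dimension at most one. So after a linear change of $y_2,y_3$ we have $f_{23}=f_{33}=0$, and again $f\in(y_1,y_2)^2$. In both cases the tangent section is singular along $y_1=y_2=0$.

Let $q=0$. If the plane cubic $f=0$ is smooth, then its Hessian is a reduced cubic and is the leading form of $H_X$. Otherwise the tangent section is a cone with vertex $p$ over a singular curve.
\end{proof}

\begin{prop}\label{prop:smoothpt}
The pair $(X,\frac25H_X)$ is lc at every smooth point $p$ of $X$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:reduce}, we may choose coordinates $(u,v,y_1,y_2,z)$ such that $p$ lies on the line $y=z=0$ and
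\[
 F=zQ(u,v)+uq_1(y)+vq_2(y)+(\text{terms of weight}\ge3)
\]
for the weights $(0,0,1,1,2)$. Here $Q(p)\ne0$, and we may take $Q=-uv$ or $Q=-u^2$. The roots of $Q$ are singular points of $X$. The bound on their corank gives $q_2\ne0$, and also $q_1\ne0$ if $Q=-uv$.

On the chart $u=1$, the initial hypersurface is the graph $z=q_1/v+q_2$ or $z=q_1+vq_2$, respectively. Identify $q_i$ with its symmetric matrix. Up to a unit, the Hessian determinant of the graph is
\begin{equation}\label{eq:line}
\begin{aligned}
 &\det(q_1)\,q_2(y)+v\det(q_2)\,q_1(y)&&\text{if }Q=-uv,\\
 &y^Tq_2\adj(q_1)q_2\,y+v\det(q_2)\,q_2(y)&&\text{if }Q=-u^2.
\end{aligned}
\end{equation}
Suppose that $\det q_2\ne0$. Then \eqref{eq:line} either has multiplicity two at $p$ or is a nonzero multiple of $(v-v(p))q_2(y)$, and we conclude by (L1) and (L3).

Suppose that $Q=-u^2$ and $q_2=y_1^2$. Then \eqref{eq:line} is $y_1^2$ times the coefficient of $y_2^2$ in $q_1$. This coefficient is nonzero, since otherwise the weights $(-1,-2,1,0,2)$ contradict stability. So the multiplicity is two.

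By symmetry, there remains the case where $Q=-uv$ and $q_1,q_2$ both have rank one. After adding linear forms in $y,z$ to $u$ and $v$, we have
\[
 F=-zuv+uq_1(y)+vq_2(y)+f(y_1,y_2,z).
\]

\emph{Case 1: $q_1$ and $q_2$ are proportional.} We may assume $q_1=q_2=y_1^2$. Then $f$ contains $y_2^3$ or $y_1y_2^2$, since otherwise the weights $(-1,-1,1,-1,2)$ contradict stability. If it contains $y_2^3$, use the weights $(0,0,3,2,6)$. If not, use $(0,0,2,1,4)$. After scaling $y_2$, the initial form of $F$ is $-zuv+(u+v)y_1^2$ plus $y_2^3$ or $y_1y_2^2$, respectively. Its Hessian divisor is
\[
 y_2\big(4uvy_1^2+(u+v)y_2^3\big)=0\qquad\text{or}\qquad y_1\big(4uvy_1^2-y_2^4\big)=0 .
\]
Both have threshold at least $1/2$ at $p$, by (L3).

\emph{Case 2: $q_1$ and $q_2$ are independent.} After renaming the variables, $F=F_{0,0}+f(x_1,x_2,x_3)$ and $p=(\alpha_1,0,0,0,\alpha_2)$ with $\alpha_1\alpha_2\ne0$. The substitution
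\[
 (x_0,x_1)\mapsto(x_0+2\mu x_1+\mu^2x_2,\ x_1+\mu x_2)
\]
and its mirror image allow us to remove $x_1x_3^2$ and $x_1^2x_3$ from $f$. Thus
\[
 f=\sum_{i=1}^3(a_ix_1^i+b_ix_3^i)x_2^{3-i}+Bx_1x_2x_3+Ax_2^3 .
\]
The weights $\pm(2,1,0,-1,-2)$ show that some $a_i$ and some $b_i$ are nonzero.

Let $\eta(x_1,x_3)$ be the restriction of $h(F)$ to the smooth surface germ $F=0$, $x_0=\alpha_1$, $x_4=\alpha_2$. The coefficients of this power series are polynomials in $a_i,b_i,B,A$ without constant term. By Lemma \ref{lem:var}, the part of $\eta$ that is linear in these parameters is
\begin{equation}\label{eq:lin}
 -32\alpha_1\alpha_2\sum_{i=1}^3\big(a_i\alpha_1^{i-3}x_1^{6-i}+b_i\alpha_2^{i-3}x_3^{6-i}\big)+(\text{terms of degree }6).
\end{equation}
Give $a_i,b_i$ degree $4-i$, give $B$ degree 2, and give $A$ degree 4. By equivariance for the weights $(0,1,2,1,0)$, the terms of $\eta$ of order $j$ in $x_1,x_3$ have degree $j-2$ in the parameters.

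If $a_3=b_3=0$, it follows that $\eta$ agrees with \eqref{eq:lin} through order five. So $\eta$ has a weighted initial form $x_1^m+x_3^n$, up to nonzero coefficients, with $m,n\le5$. Its threshold is at least $2/5$. If $a_3b_3\ne0$, then $\eta$ has an ordinary triple point.

Finally, suppose that exactly one of them is nonzero, say $a_3$. The leading form of $\eta$ is a multiple of $x_1^3$. The series $\eta(0,x_3)$ does not depend on $a_3$, because $x_1^3$ and its second derivatives vanish on $x_1=0$. So it has order four or five by the case $a_3=b_3=0$. Hence $\eta$ has a singularity of type $E_6$, $E_7$ or $E_8$, with threshold greater than $1/2$. In all cases we conclude by (L1).
\end{proof}

\subsection{Singular points}
\begin{prop}\label{prop:singpt}
The pair $(X,\frac25H_X)$ is lc at every singular point $p$ of $X$. It is not klt at a point of type $A_4$.
\end{prop}
\begin{proof}
Write $F=x_4q+f$ with $q,f\in\mathbb C[x_0,\dots,x_3]$, and let $C=(q=f=0)\subset\PP^3$. Near a smooth point of the quadric $Q=(q=0)$, take $q$ as a local coordinate. Then $F$ becomes $x_4'q+f|_Q$, so $X$ has a singularity of the same type as $C$. Hence $C$ has only singularities $A_1,\dots,A_4$ on the smooth locus of $Q$. We work on the chart $x_4=1$.

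\emph{Type $A_1$.} Use the weights $(1,1,1,1)$, which give the degeneration $x_4q+\varepsilon f$. Apply Lemma \ref{lem:var} to $x_4q$, with $\ba=(0,0,0,0,1)$ and $\bb$ on the cone $x_4=q=0$. Here $\kappa=\det(\partial_i\partial_jq)$ is constant, so the initial pair is the cone over $(Q,\frac25C)$. It is lc by (L2) and (L3), since $2-\frac25\cdot3>0$.

Now suppose that $p$ has corank one. Choose coordinates $y_1,y_2,y_3,z$ with $q=\frac12\,y\cdot y$. Put $\mathbf m=\nabla_yf_z$, $\mathbf n=y\times\mathbf m$ and $N=(\partial_{y_i}\partial_{y_j}f)$. Expanding the determinant gives
\[
 h(F)=\mathbf n^T(I+N)\mathbf n-f_{zz}\,y^T\adj(I+N)\,y .
\]
We have $\adj(I+N)=I+(\tr N)I-N+\adj N$ and $\mathbf n\cdot\mathbf n=2q\,\mathbf m\cdot\mathbf m-(y\cdot\mathbf m)^2$. Euler's identity gives $y\cdot\mathbf m=2f_z-zf_{zz}$ and $y^TNy=6f-4zf_z+z^2f_{zz}$. Since $q=-f$ on $X$, we obtain
\begin{equation}\label{eq:corank1}
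\begin{aligned}
 h(F)|_X&=4\psi+\theta,\qquad \psi=2ff_{zz}-f_z^2,\\
 \theta&=f_{zz}\big(2f\tr N-y^T\adj(N)y\big)-2f\,\mathbf m\cdot\mathbf m+\mathbf n^TN\mathbf n .
\end{aligned}
\end{equation}
The forms $\psi$ and $\theta$ have degrees four and five.

\emph{Type $A_2$.} Here we may take $f$ monic of degree three in $z$. For the weights $(1,1,1,1)$, the initial pair is the cone over $(Q,\frac25(\psi=0))$. Since $2-\frac25\cdot4>0$, it suffices to show that this surface pair is lc. The curve $\psi=0$ misses the vertex of $Q$. Elsewhere use local coordinates $(\xi,z)$, where $\xi$ parametrizes the rulings.

We have $\psi_z=12f$. So a point where $\psi$ has multiplicity at least three is a double point of $C$. If $f_{zz}=0$ there, the cubic part of $\psi$ involves $z$ but has no $z^3$ term, so it is not a cube. If $f_{zz}\ne0$, translate $z$ by a function of $\xi$ to get $f=z^3+b(\xi)z^2+d(\xi)$, with $b(0)\ne0$ and $n=\operatorname{ord}d\le5$. Then
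\[
 \psi=3z^4+4bz^3+12dz+4bd
\]
has weighted initial form $z^3+\xi^n$, up to nonzero coefficients. In both cases (L3) applies.

\emph{Types $A_3$ and $A_4$.} Here $f=l(y)z^2+r(y)z+f_0(y)$. Write $l(y)=\nu\cdot y$. Eliminating $y$ by the Morse lemma leaves
\[
 -\tfrac12(\nu\cdot\nu)z^4+r(\nu)z^5+O(z^6).
\]
So $p$ has type $A_{k-1}$, where $k=4$ if $\nu\cdot\nu\ne0$, and $k=5$ if $\nu\cdot\nu=0$ and $r(\nu)\ne0$.

The form $\theta$ has degree at most four in $z$, and its coefficient of $z^4$ is $-8(\nu\cdot\nu)l$. Suppose that $\nu\cdot\nu=0$, and let $N_1$ be the Hessian matrix of $r$. Then
\[
 (y\times\nu)^TN_1(y\times\nu)=-l^2\tr N_1+2l\,\nu^TN_1y-4r(\nu)q .
\]
Hence the coefficient of $z^3$ in $\theta$ is
\[
 4l^2\tr N_1-8l\,\nu^TN_1y+4(y\times\nu)^TN_1(y\times\nu)=-16r(\nu)q,
\]
which equals $16r(\nu)f$ on $X$. Now give each $y_i$ weight $k$ and give $z$ weight $3$. For both values of $k$, the initial pair is
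\[
 q=0,\qquad e+\gamma\,lz^k=0,\qquad\text{where } e=4lf_0-r^2\text{ and }\gamma\in\mathbb C^\times.
\]
The weight valuation has log discrepancy
\[
 (k+3)-\tfrac25\cdot4k=\tfrac35(5-k)\ge0.
\]
The corresponding valuation on $X$ has the same log discrepancy, which gives the second assertion.

It remains to check the initial pair outside the origin. Pull it back to the double cover $\mathbb A^3_{\sigma,\tau,z}$ of $(q=0)$, which is \'etale in codimension one. There $l$ and $e$ are binary forms of degrees two and eight. At points with $\sigma=\tau=0$ and $z\ne0$, the multiplicity is two.

Where $l\ne0$, the divisor is smooth unless $z=0$. For $z=0$ it has the form $\xi^n+z^k=0$, with $n$ the multiplicity of a root of $e$. Since $4lf=(2lz+r)^2+e$, the curve $C$ has an $A_{n-1}$-point over this root. So $n\le5$, and the threshold is at least $2/5$.

Finally, consider a linear factor $\xi$ of $l$, at a point with $(\sigma,\tau)\ne(0,0)$. If $k=5$, the line $l=0$ is tangent to the conic $q=0$ at $[\nu]$. There $e=-r^2\ne0$, so the divisor misses the point. If $k=4$, then $\xi$ is a simple factor of $l$, and the divisor has multiplicity at most two unless $\xi^3\mid e$. In that case $\xi$ divides $r$ and $f_0$. So $C$ is the union of the ruling $\xi=0$ and a curve with discriminant $-e/\xi^2$. As $C$ has no triple point on the smooth locus of $Q$, we get $\xi^4\nmid e$. The divisor is then smooth or of the form $\xi(\xi^2+z^4)=0$. We conclude by (L1)--(L3).
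\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lct}]
The proofs of Lemma \ref{lem:reduce} and of Propositions \ref{prop:smoothpt} and \ref{prop:singpt} exhibit a nonzero initial form of $h(F)|_X$ at each point. So $X\notin Z$, and the two propositions give the theorem.
\end{proof}

\section{K-polystable pairs and wall crossing}\label{sec:wall}

\subsection{The pair on the wall}
\begin{prop}\label{prop:pstar}
The pair $(X_*,c_0D_*)$ is K-polystable.
\end{prop}
\begin{proof}
The pair is klt by Lemma \ref{lem:lc}, and the Futaki character of $T$ vanishes by \eqref{eq:futT}. We check the other conditions of Theorem \ref{thm:cx1}. The $T$-invariant prime divisors on $X_*$ contained in a coordinate hyperplane are
\begin{gather*}
 \Pi_0=(x_0=x_4=0),\quad \Pi_1=(x_0=x_1=0),\quad \Pi_2=(x_3=x_4=0),\\
 Q_1=(x_1=x_3^2-x_2x_4=0),\quad Q_2=(x_3=x_1^2-x_0x_2=0),\quad Y=(x_2=0).
\end{gather*}
The others are the quartic surfaces
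\[
 Y_\mu=\big(x_0x_2=(1+\mu)x_1^2,\ \ x_2x_4=(1+\mu^{-1})x_3^2\big),\qquad\mu\ne0,-1 .
\]
We have $D_*=2\Pi_1+2\Pi_2+Y+Y_\zeta+Y_{\zeta^{-1}}$, where $\zeta^2-\zeta+1=0$.

Only $\Pi_1$ and $\Pi_2$ are not vertical. They define the weight valuations of $w(1,0)$ and $w(0,1)$, so $\beta=0$ for them.

For the vertical divisors write $\beta=A-\frac{12}{11}S$, with $S$ computed for $\OO(1)$. We have $S\le\frac34\tau$, where $\tau$ is the pseudoeffective threshold \cite[Proposition 2.1]{Fuj19}. The divisors $Y$ and $Y_\mu$ have $A\ge9/11$. Moreover $S(Y)=1/4$, and comparing degrees gives $\tau(Y_\mu)\le3/4$. So $\beta>0$ for them.

The divisors $\Pi_0,Q_1,Q_2$ have $A=1$. A general hyperplane $x_0=\mu x_4$ cuts out $\Pi_0$ and the smooth quadric $x_1^2+\mu x_3^2=\mu x_2x_4$. This quadric meets $\Pi_1\cup\Pi_2\supset R$ only at the node of $R$. So a general line on it lies in the smooth locus of $X_*$, and meets each of $\Pi_0,Q_1,Q_2$ without lying on it. Such lines cover a dense subset of $X_*$, so $\tau\le1$ for the three divisors. Hence $\beta\ge1-\frac9{11}>0$.
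\end{proof}

\subsection{The modular interpretation of the ball quotient}
\begin{prop}\label{prop:ps}
The variety $\widehat P$ is the preimage of $P^{ss}$ in $U$. The pairs of types \textup{(a), (b), (c)} in Theorem \ref{thm:ACT} are K-polystable for $0<c<2/5$. Those of type \textup{(d)} are K-polystable for $0<c<c_0$ and K-semistable for $c=c_0$. In particular, $\widehat P^{ss}\subset U_c$ for $0<c\le c_0$.
\end{prop}
\begin{proof}
By Theorem \ref{thm:lct}, Lemma \ref{lem:lc}(3) and \eqref{eq:hAB}, the chordal cubic is the only GIT-polystable cubic in $Z$. So it lies in the closure of every orbit in $Z\cap P^{ss}$. By Proposition \ref{prop:smooth}, the scheme $Z\cap P^{ss}$ is the reduced chordal orbit. This gives the first assertion.

Pairs of types (a), (b), (c) are lc for $c=2/5$, by Theorem \ref{thm:lct} and Lemma \ref{lem:lc}. Pairs of type (d) degenerate to $p_*$, so they are K-semistable for $c=c_0$. In all cases the underlying cubic $X$ is K-polystable. Apply Lemma \ref{lem:int} with $c_1=0$. It shows that the pair is K-semistable in the stated open range, and that a special test configuration with Futaki invariant zero comes from a one-parameter subgroup of $\Aut(X)$. We must show that its central fiber is isomorphic to the given pair.

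If $X$ is not chordal, this holds because $\Aut(X)$ preserves $H_X$. If $X$ is chordal, a nontrivial one-parameter subgroup is conjugate to a positive multiple of $w=(0,1,2,3,4)$. The initial divisor is then $D_g$ with $g_1=s^k$, where $k$ is the multiplicity of the original divisor of degree 12 at $s=0$. By \eqref{eq:Dg} we have $d=6$ and $d'=k+4$ in \eqref{eq:fut}, so $\Fut_c(w)=c(6-k)$. Hence $k=6$, and both the pair and the central fiber correspond to $6p+6q$.

The last assertion follows from the openness of K-semistability.
\end{proof}

\begin{thm}\label{thm:BB}
For $0<c\le c_0$, the stack $\CM_c$ equals $[U_c/G]$ and is smooth. For $c<c_0$ it is independent of $c$, and $M_c\cong\widehat M$. For $c=c_0$, the period map extends to an isomorphism $M_{c_0}\cong\BB$ that sends $p_*$ to $q_*$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:ps}, there is a $G$-invariant dominant morphism $\widehat P^{ss}\to M_c$. It descends to $\pi_c\colon\widehat M\to M_c$, which is surjective because $\widehat M$ is proper. So the closed points of $\CM_c$ are the K-polystable degenerations of the pairs in Theorem \ref{thm:ACT}. For $c<c_0$ these are the pairs of types (a)--(d). For $c=c_0$ they are $p_*$ and the pairs of types (a)--(c).

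All of them are smooth points of $U$, by Proposition \ref{prop:smooth}. An open substack of $\CM_c$ containing all closed points is the whole stack. So \eqref{eq:open} shows that $\CM_c=[U_c/G]$ and that this stack is smooth. For the same reason it is constant for $c<c_0$. It follows that $M_c$ is normal \cite[Theorem 4.16]{Alp13}.

Distinct orbits in $U$ give non-isomorphic pairs. Hence $\pi_c$ is bijective for $c<c_0$, and it is an isomorphism by Zariski's main theorem. The morphism $\pi_{c_0}$ contracts $\mathcal T$ and identifies no other points. Thus $\pi_{c_0}$ and the period map $\widehat M\to\BB$ are birational morphisms onto normal projective varieties, and they have the same fibers. Their targets are therefore isomorphic, compatibly with the two morphisms.
\end{proof}

\subsection{Wall crossing morphisms}
Let $U_+\subset U_{c_0}$ be the open set where $(X,\frac25D)$ is lc. Let $\Sigma\subset U$ be the union of the orbits of the pairs $(X_*,D_g)$ for which $g_1,g_2$ are monic sextics and neither is a sixth power. These pairs have initial pair $p_*$ for $w(1,1)$. So $\Sigma\subset U_+$ by Lemma \ref{lem:lc}.

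\begin{lem}\label{lem:plus}
Let $(X,D)\in U_{c_0}$, and suppose that $(X,cD)$ is K-semistable for some $c>c_0$. Then $(X,D)\in U_+$. If it lies over $q_*$, then $(X,D)\in\Sigma$.
\end{lem}
\begin{proof}
A pair not lying over $q_*$ degenerates to one of type (a), (b) or (c), so it belongs to $U_+$. Suppose that $(X,D)$ lies over $q_*$. Then it has a special degeneration to $p_*$. After a change of coordinates, this degeneration is given by a one-parameter subgroup of $G$ fixing $p_*$, hence by some $w(m,n)$. By \eqref{eq:futT}, we have $m+n\ge0$.

We claim that $X\cong X_*$. The pairs with this property form a smooth locally closed subvariety $V\subset E$, which is a $\PP^{12}$-bundle over $G\cdot X_*$. At $p_*$, the normal line of $E$ in $U$ is spanned by the deformation $x_2^3$ of $F_{0,0}$. The normal space of $V$ in $E$ is that of $G\cdot X_*$ in $Z$. It is the space of cubics containing $R$, modulo the Jacobian ideal
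\[
 J=(x_3^2-x_2x_4,\ x_1x_4,\ x_0x_4,\ x_0x_3,\ x_1^2-x_0x_2).
\]
The ideal of $R$ is $J+(x_1x_3)$, so this space is spanned by $x_1x_2x_3$.

The monomials $x_2^3$ and $x_1x_2x_3$ have weights $0$ and $m+n$. Neither exceeds the weight $2(m+n)$ of $F_{0,0}$, so no direction normal to $V$ is attracted to $p_*$. By the theorem of Bia{\l}ynicki-Birula \cite{BB73}, the sets of points flowing to $p_*$ in $U_{c_0}$ and in $V$ are affine spaces of the same dimension. The second is an invariant neighborhood of $p_*$ in the first, so they coincide. This proves the claim.

So the pair is isomorphic to some $(X_*,D_g)$. Since it specializes to $p_*$ within $V$, the section $g$ does not vanish at the node. Thus we may take $g_1,g_2$ monic of degree six. If $g_1$ is a sixth power, translate $s$ so that $g_1=s^6$. Then $w(-2,1)$ degenerates the pair to $p_*$ with negative Futaki invariant, a contradiction. The same applies to $g_2$.
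\end{proof}

\begin{thm}\label{thm:flip}
For $c_0<c<2/5$ we have $\CM_c=[U_+/G]$. The induced morphism $M_c\to\BB$ is an isomorphism over $\BB\setminus\{q_*\}$. Its fiber over $q_*$ has dimension eight, and the points of this fiber are the unordered pairs of points of $\PP(2,3,4,5,6)$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:int}, $U_+\subset U_c$ throughout this range. Theorem \ref{thm:K} and Lemma \ref{lem:plus} then give $\CM_{c_0+\varepsilon}=[U_+/G]$ for $0<\varepsilon\ll1$. By Lemma \ref{lem:int}, the closed points of this stack remain K-polystable for $c>c_0+\varepsilon$. The induced morphism $M_{c_0+\varepsilon}\to M_c$ is proper and dominant, hence surjective. So the open substack $[U_+/G]$ contains all closed points of $\CM_c$, and it equals $\CM_c$.

The preimage of $\BB\setminus\{q_*\}$ in $\CM_{c_0}$ is contained in $[U_+/G]$. The uniqueness of good moduli spaces gives the second assertion.

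By Lemma \ref{lem:plus}, the part of $U_+$ over $q_*$ is $\Sigma$. Its points have finite stabilizers, so all its orbits are closed in $U_+$. Translating $s$ and $t$ puts $g$ in the form
\begin{equation}\label{eq:sextics}
 g_1=s^6+\sum_{j=2}^6u_js^{6-j},\qquad g_2=t^6+\sum_{j=2}^6v_jt^{6-j},
\end{equation}
with $(u_j)\ne0$ and $(v_j)\ne0$. The remaining automorphisms of $X_*$ scale $s$ and $t$ independently and exchange them. This gives the description of the fiber.
\end{proof}

Let $L$ be the pullback of $\OO_P(1)$. The classes $L$ and $E$ descend to $\widehat M$ and span $\operatorname{Pic}(\widehat M)_{\mathbb Q}$.

\begin{cor}\label{cor:HKL}
The class $\lambda=10L-E$ is a positive multiple of the Hodge class. For $0<c<2/5$, the space $M_c$ is the ample model of
\[
 \lambda+\frac{2-11c}{2+13c}\,E .
\]
In particular, the wall crossing at $c_0$ is a flip.
\end{cor}
\begin{proof}
Let $\pi\colon(\mathcal X,\mathcal D)\to U_c$ be the universal pair, and let $H$ be the hyperplane class of $\PP^4$. The hypersurface $\mathcal X$ has class $3H+L$. Moreover, $K_{\mathcal X/U_c}=-2H+L$ and $\mathcal D=5H+5L-E$. So the CM class is
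\[
 -\pi_*(-K_{\mathcal X/U_c}-c\mathcal D)^4=(2-5c)^3\big((10+65c)L-12cE\big).
\]
This is a positive multiple of the displayed class. It is ample on $M_c$, and $M_c$ is isomorphic to $\widehat M$ in codimension one. So $M_c$ is its ample model.

For $c=c_0$ we find that $\lambda$ is the pullback of an ample class on $\BB$, as is the Hodge class. Both have degree zero on $\mathcal T$, so they are proportional. Finally, $E$ is relatively ample over $\BB$ for $c<c_0$ and relatively anti-ample for $c>c_0$, and both morphisms to $\BB$ are small.
\end{proof}

\begin{rmk}
The proof of Lemma \ref{lem:plus} also describes the cusp $q_*$. The normal space to the orbit of $p_*$ in $U$ is $\mathbb A^{12}$, with coordinates $A$, $B$ and the $u_j,v_j$ of \eqref{eq:sextics}. Their weights under $w(m,n)$ are
\[
 -2(m+n),\qquad-(m+n),\qquad jm,\qquad jn\qquad(2\le j\le6).
\]
By the slice theorem \cite{AHR20}, $\BB$ is \'etale locally at $q_*$ the quotient of the toric variety $\mathbb A^{12}/\!\!/T$ by an involution. The curve $\mathcal T$ comes from the plane $u=v=0$. The eight-dimensional locus that replaces it comes from the subspace $A=B=0$.
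\end{rmk}

\end{document}
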